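\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsthm,mathtools,hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\BB{\mathbb{B}}
\newcommand\Sch{\mathbb{S}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cG{\mathcal{G}}
\newcommand\cHH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fS{\mathfrak{S}}
\newcommand\fp{\mathfrak{p}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
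\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\title{The Stable Cohomology of the Hyperelliptic Locus in Torelli Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The components of the hyperelliptic locus in genus $g$ Torelli space are classifying spaces for the hyperelliptic Torelli group. We determine their rational cohomology in each degree, together with its symplectic action, once $g$ is large. It is the tensor product of the cohomology of the level 4 hyperelliptic mapping class group, an exterior algebra on classes of degrees $1,5,9,\ldots$, and an explicit algebraic representation built from set partitions with even blocks. In particular, each Betti number is eventually a polynomial in $g$.
\end{abstract}
\maketitle

\section{Introduction}
Fix a closed oriented surface $S_g$ of genus $g\geq 2$ together with a hyperelliptic involution. The mapping classes commuting with the involution form the \emph{hyperelliptic mapping class group} $\Delta_g$. Its action on $H_1(S_g,\ZZ)$ gives an exact sequence
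$$1\rightarrow T\Delta_g\rightarrow \Delta_g\rightarrow G_g\rightarrow 1,$$
in which $T\Delta_g$ is the \emph{hyperelliptic Torelli group} and $G_g$ has finite index in $\Sp_g(\ZZ)$, the group of integral symplectic $2g\times 2g$ matrices. We write $\Delta_g[m]$ for the preimage of the level $m$ subgroup $\Sp_g(\ZZ)[m]$. A component $\cHH_g[0]$ of the hyperelliptic locus in Torelli space is a $K(T\Delta_g,1)$, and Hain \cite{hain} posed the problem of computing its homology.

Most known results say that this homology is large. Brendle-Childers-Margalit \cite{bcm} proved that $T\Delta_g$ has cohomological dimension $g-1$ and infinitely generated top homology. The compact type closure $\cHH^c_g[0]$ is simply-connected by Brendle-Margalit-Putman \cite{bmp}, yet Kordek \cite{kordek} proved that $H_2(\cHH_g^c[0],\QQ)$ is infinite-dimensional for $g\geq 3$. He asked whether this forces the same for $\cHH_g[0]$. In degree 1, Kordek-Margalit \cite{km} gave a quartic lower bound for the Betti number, and Luo-Watanabe \cite{lw} recently proved that $H_1(T\Delta_g,\ZZ)$ is finitely generated for $g\geq 3$.

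For the full Torelli group, the stable rational cohomology is now known, by a conditional computation of Kupers and Randal-Williams \cite{krw} and the finiteness and algebraicity theorems of Gaifullin \cite{gaifullin}. Our purpose is to prove the hyperelliptic counterpart of these results.

The statement requires some notation. Let $\beta_{2m}$ be the reduced rational homology of the poset of partitions of $\{1,\ldots,2m\}$ into at least two blocks, all of even size. It is concentrated in degree $m-2$, and its character under the symmetric group $\fS_{2m}$ is known \cite{chr}. Regard it as ungraded, and for a vector space $A$ put
$$\BB_m(A)=(\beta_{2m}\otimes\sgn\otimes A^{\otimes 2m})_{\fS_{2m}}.$$
In terms of Schur functors, $\BB_1=\Sch_{11}$, $\BB_2=\Sch_{22}$ and $\BB_3=\Sch_{321}$. Let $U$ be the standard $(2g+1)$-dimensional representation of $\fS_{2g+2}$, on which $G_g$ acts by permuting the Weierstrass points. Define $\cG(A)$ to be the free graded-commutative algebra on
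$$\BB_m(A)\ \text{ in degree } m-1\ \ (m\geq 2),\qquad U\otimes\BB_m(A)\ \text{ in degree } m\ \ (m\geq 1).$$
Decompose it functorially as $\cG(A)=\bigoplus_\lambda\cG^\bullet_\lambda\otimes\Sch_\lambda(A)$, and set
$$\cV^\bullet=\bigoplus_\lambda\cG_\lambda^\bullet\otimes V_\lambda,$$
where $V_\lambda$ is the irreducible representation of $\Sp_g$ with highest weight $\lambda$. Only partitions with $|\lambda|\leq 4k$ occur in $\cV^k$.

\begin{theorem}\label{main}
Fix $k\geq 0$. For all sufficiently large $g$ there is, in degrees at most $k$, an isomorphism of graded $G_g$-modules
$$H^\bullet(T\Delta_g,\QQ)\cong H^\bullet(\Delta_g[4],\QQ)\otimes{\textstyle\bigwedge}[y_1,y_5,y_9,\ldots]\otimes\cV^\bullet,$$
where $y_i$ is an invariant class of degree $i$.
\end{theorem}

Unlike the stable cohomology of the full Torelli group, this is not an algebraic representation. The theorem says that the failure comes entirely from the finite cover of level 4, whose cohomology is a sum of cohomology groups of rank one local systems indexed by graphs; see (\ref{graphs}).

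For example, when $g$ is large,
$$H^1(T\Delta_g,\QQ)\cong H^1(\Delta_g[4],\QQ)\oplus\QQ\oplus\cV^1,\qquad \cV^1=V_{22}\oplus(U\otimes V_{11}).$$
The summands $H^1(\Delta_g[4],\QQ)$ and $V_{22}$ account for the lower bound in \cite{km}, and $\QQ$ is the invariant line found in \cite{kordek}. In the next degree,
$$H^2(T\Delta_g,\QQ)\cong H^2(\Delta_g[4],\QQ)\oplus\big(H^1(\Delta_g[4],\QQ)\otimes(\QQ\oplus\cV^1)\big)\oplus\cV^1\oplus\cV^2,$$
where
\begin{align*}
\cV^2={}&V_{321}\oplus V_{431}\oplus V_{3221}\oplus\big(U\otimes(V_{22}\oplus V_{33}\oplus V_{321}\oplus V_{2211})\big)\\
&\oplus\big(\Sym^2U\otimes V_{211}\big)\oplus\big({\textstyle\bigwedge^2}U\otimes(V_{22}\oplus V_{1111})\big).
\end{align*}

\begin{corollary}\label{cor}
Fix $k\geq 0$. For all sufficiently large $g$:
\begin{enumerate}
\item the dimension of $H_k(\cHH_g[0],\QQ)$ is finite and is given by a polynomial in $g$;
\item $\Sp_g(\ZZ)[4]$ acts algebraically on $H_k(\cHH_g[0],\QQ)$;
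\item the restriction map $H^k(\Delta_g[4],\QQ)\rightarrow H^k(T\Delta_g,\QQ)$ is injective.
\end{enumerate}
\end{corollary}

Thus, in large genus, the infinite second homology of $\cHH_g^c[0]$ is due to the boundary alone, and Kordek's question \cite[Question 1]{kordek} has a negative answer for such $g$.

Our proof does not give an explicit lower bound for $g$, and we do not determine the cup product.

\begin{question}
Does Theorem \ref{main} hold in a range of degrees that is linear in $g$?
\end{question}

As in \cite{krw}, we recover the cohomology of the Torelli group from twisted cohomology of the ambient group. This requires knowing in advance that the former is finite-dimensional, and here it also requires bounds on its level and its highest weights. We follow Gaifullin in deducing finiteness from unipotence and bounded generation. His source of unipotence, the complex of homologous curves, is not available, because distinct disjoint symmetric nonseparating curves are never homologous. Instead we move homology classes into small discs and then push pairs of spare branch points through those discs. Point pushing also underlies the degree 1 argument of \cite{lw}. Our twisted computation extends to finite level that of Bergstr\"om-Diaconu-Petersen-Westerland \cite{bdpw} for the full braid group, by a different method.

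Section 2 fixes notation and states the results that we quote. Section 3 proves that two complexes of arcs are highly acyclic, and Section 4 proves vanishing results for the homology of braid groups. These are combined in Section 5 to prove finiteness. Section 6 contains the twisted computation and ends with the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\section{Background}
\subsection{Braids and Double Covers}
An \emph{odd disc} is a closed disc $D$ with an odd number of marked points. Let $H(D)$ be the first integral homology of the double cover branched over these points. It is a unimodular symplectic lattice, and $H(D)/2H(D)$ is the group of even sets of marked points. An embedded arc joining two marked points, and missing the others, lifts to a closed curve. The \emph{class} of the arc is the class of this curve. It is defined up to sign and reduces modulo 2 to the pair of endpoints.

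Let $P(D)$ be the pure braid group of $D$, and let $I(D)$ be the kernel of its action on $H(D)$. The image is the level 2 subgroup $\Gamma(D)$ of $\Sp(H(D))$, by \cite{acampo} and \cite[Theorem 3.3]{bmfour}. If $D'\subset D$ is an odd disc, then $H(D')$ is an orthogonal summand of $H(D)$ and $P(D')$ acts trivially on its complement. Hence $I(D')=P(D')\cap I(D)$.

When $D$ has $n=2g+1$ marked points we write $P_n$, $I_n$ and $\Gamma=\Sp_g(\ZZ)[2]$. There is a surjection $P_n\rightarrow\Delta_g[2]$ whose kernel is generated by the square of the full twist. It restricts to the projection $I_n\cong T\Delta_g\times\ZZ\rightarrow T\Delta_g$ \cite[Theorem 4.2]{bmpush}. Since the total winding number is non-zero on the kernel, for every $\QQ\Delta_g[2]$-module $R$ we have
\begin{equation}\label{circle}
H^\bullet(P_n,R)\cong H^\bullet(\Delta_g[2],R)\otimes H^\bullet(S^1,\QQ).
\end{equation}

For $u,v\in H(D)$ with $\langle u,v\rangle=0$, define
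$$t_u(x)=x+\langle u,x\rangle u,\qquad E(u,v)(x)=x+\langle u,x\rangle v+\langle v,x\rangle u.$$
Then $t_{u+v}=t_ut_vE(u,v)$ and $E(u,u)=t_u^2$. The full twist about an arc of class $u$ acts as $t_u^2$. A curve surrounding just two disjoint arcs, of classes $u$ and $v$, lifts to two curves of class $u\pm v$. Composing the twist about this curve with the inverse twists about the two arcs pushes one arc around the other. This braid acts as $E(u,v)^{\pm2}$.

\begin{lemma}\label{basic}
Let $D$ be an odd disc.
\begin{enumerate}
\item $\Gamma(D)$ acts transitively on ordered bases of isotropic summands with a given reduction modulo 2. In particular, such a basis consists of the classes of disjoint arcs if its reduction consists of disjoint pairs.
\item Let $\alpha_1,\ldots,\alpha_p$ be disjoint arcs with classes $e_1,\ldots,e_p$, and let $w$ be orthogonal to all of the $e_i$. Then some pure braid fixing every $\alpha_i$ acts as $E(w,e_1)^2$ times a power of $t_{e_1}$.
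\end{enumerate}
\end{lemma}
\begin{proof}
The integral symplectic group is transitive on such bases of a given length, and the stabilizer of one maps onto the stabilizer of its reduction. This gives (1). For (2), the map $w\mapsto E(w,e_1)$ is a homomorphism modulo powers of $t_{e_1}$. The possible $w$ are generated by the $e_i$ and the classes of arcs disjoint from the $\alpha_i$, and we may push $\alpha_1$ around these arcs and around $\alpha_2,\ldots,\alpha_p$.
\end{proof}

\subsection{Symplectic Groups}\label{facts}
Let $g\geq 2$ and let $G\subset\Sp_g(\ZZ)$ have finite index. We use the following results.
\begin{enumerate}
\item[(a)] (Bass-Milnor-Serre \cite[\S16]{bms}) Every finite-dimensional complex representation of $G$ is algebraic on a subgroup of finite index. It is therefore a direct sum of irreducible \emph{constituents} $W\otimes V_\lambda$, where $W$ has finite image.
\item[(b)] (Mennicke \cite{mennicke}) The elements $t_x^m$, for $x\in\ZZ^{2g}$, generate $\Sp_g(\ZZ)[m]$.
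\item[(c)] (Tavgen \cite{tavgen}; see \cite{gaifullin} for this form) There are $x_1,\ldots,x_N\in\ZZ^{2g}$ such that $\Sp_g(\ZZ)=\langle t_{x_1}\rangle\cdots\langle t_{x_N}\rangle$.
\item[(d)] (Borel \cite{borel}; see \cite{tshishiku} for the range) In degrees less than $g$, the groups $H^\bullet(G,V_\lambda)$ vanish for $\lambda\neq 0$, and $H^\bullet(G,\QQ)=H^\bullet(\Sp_g(\ZZ),\QQ)$ is a polynomial algebra on classes of degrees $2,6,10,\ldots$.
\item[(e)] (The branching rule) Let $h<g$. The restriction of $V_\lambda$ to $\Sp_h$ contains $V_{(\lambda_1,\ldots,\lambda_h)}$, and each of its constituents $V_\mu$ has $|\mu|\leq|\lambda|$. It has a non-zero invariant vector only if $\lambda$ has at most $2(g-h)$ rows.
\end{enumerate}

\section{The Combinatorics of Arcs}
\begin{remark}
In Sections 3--5, homology has $\CC$-coefficients unless others are shown. A complex is \emph{$j$-acyclic} if its reduced homology vanishes in degrees at most $j$. The vertices of our complexes are isotopy classes of arcs, and the simplices are systems that can be realized disjointly, endpoints included. As usual, links are identified with complexes on the cut surface.
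\end{remark}

\subsection{Arcs Through Prescribed Points}
Let $Y$ be a connected compact surface with marked points, and let $X_1,\ldots,X_p$ be disjoint sets of marked points, each with at least two elements. An arc of \emph{type} $i$ is an embedded arc that contains $X_i$, has its endpoints in $X_i$, and misses the other marked points. Let $\cB$ be the complex of arcs of these $p$ types. The next proof is Hatcher's surgery argument \cite{hatcher}, in the form with mutual links used for matching complexes in \cite{bfmwz}.

\begin{lemma}\label{types}
If $p\geq 2j+3$, then $\cB$ is $j$-acyclic.
\end{lemma}
\begin{proof}
We induct on $j$, the case $j=-1$ being clear. Vertices of type $p$ are pairwise non-adjacent and have $(j-1)$-acyclic links. Thus every $j$-cycle is homologous to a cycle $c$ with no vertex of type $p$. Fix an arc $\alpha$ of type $p$. Represent the vertices of $c$ by arcs so that each simplex of $c$ is realized disjointly and all crossings with $\alpha$ are transverse and distinct.

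Let $\delta$ be the segment of $\alpha$ from one endpoint to the first crossing, which lies on an arc $v$. Push $v$ along $\delta$ and over its end to obtain $v'$. Write $c=v*c'+c''$, where $c''$ does not involve $v$. Then $c'$ is a reduced $(j-1)$-cycle of arcs that miss the tree $v\cup\delta$. In the complement of this tree, the complex of arcs of the remaining $p-2$ types is $(j-1)$-acyclic, so $c'=\partial d$ there. The chain $(v-v')*d$ shows that $c$ is homologous to $v'*c'+c''$, which has one crossing fewer. Repeating this moves $c$ into the link of $\alpha$, so $c$ bounds.
\end{proof}

\subsection{Neutral Tethers}
Let $D$ be an odd disc and $F$ a set of $2\rho+1$ marked points. Let $L\subset H(D)$ be a unimodular sublattice of rank $2\rho$ whose elements reduce modulo 2 to subsets of $F$. The basic example is $L=H(D_0)$ for a disc $D_0$ with marked set $F$. Call the marked points outside $F$ \emph{free}. An arc joining two free points is \emph{neutral} if its class is orthogonal to $L$.

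Choose distinct points $z_{x,x'}\in\partial D$, one for each ordered pair of free points. A \emph{tether} is an embedded arc that starts at $z_{x,x'}$, passes through $x$, ends at $x'$ and misses the other marked points. Its \emph{head} runs from $x$ to $x'$ and has a class $e$. Its \emph{tail} runs from $z_{x,x'}$ to $x$ and lifts to a proper arc. The double cover has connected boundary, so this arc has a class $f\in H(D)$, and $\langle e,f\rangle=\pm1$. The tether is \emph{neutral} if $e$ and $f$ are orthogonal to $L$. Pushing a tether across the whole of a neutral arc changes $e$ or $f$ by a multiple of the class of that arc, and so preserves neutrality.

An \emph{obstacle} is a finite forest $O\subset D$ containing a family of disjoint neutral arcs whose endpoints are all the marked points in $O$. Each component may meet $\partial D$ at most once, at a point $z_{x,x'}$ belonging to one of these arcs. Let $\cA(O)$ and $\cT(O)$ be the complexes of neutral arcs and of neutral tethers in $D-O$.

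\begin{proposition}\label{tethers}
Given $j$ and $\rho$, the complex $\cT(O)$ is $j$-acyclic whenever the number of free points outside $O$ is sufficiently large.
\end{proposition}
\begin{proof}
\emph{Step 1: every neutral arc $\alpha$ in $D-O$ is the head of a neutral tether in $D-O$.}
Let $e$ be the class of $\alpha$. Choose a tail, of class $f$, that misses the neutral arcs of $O$. It ends outside $F$, so $f$ pairs evenly with $L$. The projection of $f$ to $L$ is therefore $2w$ for some $w\in L$. By Lemma \ref{basic}(2), applied to $\pm w$, a braid fixing $\alpha$ and the neutral arcs of $O$ carries $f$ to $f-2w$ plus a multiple of $e$. This gives a neutral tether. Its tail may cross the other edges of $O$. We remove these crossings by pushing across subtrees that miss $\partial D$. This passes only across whole neutral arcs, so it preserves neutrality.

\emph{Step 2: a disc $D'$ whose marked points are $b=2^{2\rho}+1$ free points contains a neutral arc.}
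Let $L'$ be the saturation of the projection of $L$ to $H(D')$. Each marked point of $D'$ defines a linear form on $L'/2L'$ by membership, and two points $x,x'$ must define the same form. So $\{x,x'\}$ is orthogonal to $L'/2L'$. Because $L'$ is a summand, $\{x,x'\}$ lifts to a primitive vector of $H(D')$ orthogonal to $L'$. This is the class of an arc by Lemma \ref{basic}(1).

\emph{Step 3: $\cA(O)$ is $j$-acyclic when there are enough free points outside $O$.}
We use a retraction trick of Putman \cite{putman}. Choose $p$ disjoint sets of $b$ free points outside $O$, with $p$ large, and form the complex $\cB$ of Lemma \ref{types} in $D-O$. Let $\cU$ be the complex of disjoint systems with vertices in $\cA(O)$ or $\cB$, and filter it by the number of vertices in $\cA(O)$. An $i$-simplex $\sigma$ of $\cA(O)$ contributes $\widetilde H_{\bullet-i-1}$ of its link in $\cB$. That link is again of the form in Lemma \ref{types}, with at least $p-2i-2$ types. Hence $\cU$ is $j$-acyclic for large $p$. By Step 2 we can send each vertex of $\cB$ to a neutral arc in its regular neighborhood. This retracts $\cU$ onto $\cA(O)$.

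\emph{Step 4.} We induct on $j$. Steps 1 and 2 give the case $j=-1$. Let $\cU'$ be the complex of disjoint systems with vertices in $\cA(O)$ or $\cT(O)$. Filtering by the number of tethers and applying Step 3 to the complexes $\cA(O\cup\sigma)$ shows that $\cU'$ is $j$-acyclic. Now filter by the number of vertices in $\cA(O)$ instead. An $i$-simplex $\sigma$ of $\cA(O)$ contributes $\widetilde H_{j-i}(\cT(O\cup\sigma))$ to $H_{j+1}(\cU',\cT(O))$, and by induction this vanishes for $i\geq 1$. So $\widetilde H_j(\cT(O))$ is spanned by cycles $c$ that lie in $\cT(O\cup\alpha)$ for some neutral arc $\alpha$.

Extend $\alpha$ to a neutral tether $\gamma$ by Step 1, and remove the crossings of $c$ with the tail of $\gamma$ as in Lemma \ref{types}. Namely, let $\delta$ be the segment of the tail from $\alpha$ to the first crossing, which lies on a tether $v$. Pushing $v$ along $\delta$ and across $\alpha$ gives a neutral tether $v'$. The forest $O\cup v\cup\delta\cup\alpha$ is an obstacle, so its complex of neutral tethers is $(j-1)$-acyclic. We may therefore replace $v$ by $v'$ without changing the class of $c$. Eventually $c$ lies in the link of $\gamma$, so it bounds.
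\end{proof}

Let $\Gamma(L)\subset\Gamma(D)$ be the level 2 subgroup of $\Sp(L)$, acting trivially on $L^\perp$.

\begin{proposition}\label{descent}
Fix $k$ and $\rho$, and let $s$ be a sufficiently large odd number. Suppose that $D$ has $n\geq s$ marked points. Put $M=H_k(I(D))$. Let $M^0\subset M$ be the sum of the images of the $H_k(I(D'))$, where $D'$ ranges over the discs with $s$ marked points such that $L\subset H(D')$.

Then $M/M^0$ has a finite filtration by $\Gamma(L)$-modules whose graded pieces are subquotients of direct sums of modules $H_q(I(D''))$. Here $q<k$, and $D''$ is an odd disc with at least $s-2k$ marked points such that $L\subset H(D'')$.
\end{proposition}
\begin{proof}
We induct on $n$; for $n=s$ there is nothing to prove. If $n\geq s+2$, then $\cT=\cT(\emptyset)$ is $(k-1)$-acyclic by Proposition \ref{tethers}. The preimage of $\Gamma(L)$ in $P(D)$ acts on $\cT$, and the stabilizer of a simplex fixes it pointwise.

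Cutting along a $p$-simplex $\sigma$ leaves a disc $D_\sigma$ with $n-2p-2$ marked points, and the stabilizer of $\sigma$ in $P(D)$ is $P(D_\sigma)$. The classes of the heads and tails span $H(D_\sigma)^\perp$, so $L\subset H(D_\sigma)$. Thus every element of $\Gamma(L)$ lifts to the stabilizer of $\sigma$. It follows that $\Gamma(L)$ acts on the equivariant homology spectral sequence
$$E^1_{p,q}=\bigoplus_{\sigma\in\cT_p/I(D)}H_q(I(D_\sigma))\implies H^{I(D)}_{p+q}(\cT)$$
summand by summand, through the inclusions $\Gamma(L)\subset\Gamma(D_\sigma)$. The abutment maps onto $M$ in degree $k$. The terms with $1\leq p\leq k$ have the required form, and the inductive hypothesis applies to each summand with $p=0$.
\end{proof}

\section{Homological Computations}
\subsection{Rank One Local Systems}
Let $Y$ be a disc with finitely many holes or punctures. Let $P_m(Y)$ be the fundamental group of its ordered configuration space $\Conf_m(Y)$. The full twists about arcs joining two given strands are all conjugate in $P_m(Y)$.

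\begin{lemma}\label{matching}
Let $R$ be a representation of $P_m(Y)$ over a field of characteristic zero. Suppose there are $2q+1$ disjoint pairs of strands whose full twists $\tau$ act with $\tau-1$ invertible. Then $H_i(P_m(Y),R)=0$ for $i\leq q$.
\end{lemma}
\begin{proof}
The complex of arcs joining these pairs is $(q-1)$-acyclic by Lemma \ref{types}. The stabilizer of each simplex has one of the $\tau$ in its center, so its homology with coefficients in $R$ vanishes.
\end{proof}

Let $\chi$ be a character of $P_m(Y)$ over such a field. Call a strand \emph{active} if $\chi$ is non-trivial on the kernel of the map that forgets it.

\begin{lemma}\label{active}
If $H_q(P_m(Y),\chi)\neq 0$, then at most $6q$ strands are active. The same holds for cohomology.
\end{lemma}
\begin{proof}
Choose a maximal family of disjoint pairs of strands on whose twists $\chi$ is non-trivial. By Lemma \ref{matching} it involves at most $4q$ strands. Let $J$ be the set of the remaining active strands, and let $Y'$ be $Y$ punctured at the strands outside $J$. The normal subgroup $P_J(Y')$ has non-zero homology with coefficients in $\chi$ in some degree at most $q$.

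By maximality, $\chi$ extends from $\Conf_J(Y')$ to $(Y')^J$, where it is an external product of non-trivial characters. Consider the Leray spectral sequence of this inclusion \cite{totaro}. Its $E_2$ page is a sum over set partitions $\pi$ of $J$ of copies of the twisted cohomology of $(Y')^\pi$, shifted up by $|J|-|\pi|$. A block of size $a\geq 2$ contributes at least $a-1$ to the degree. A singleton contributes at least $1$, since its twisted $H^0$ vanishes. So the cohomology, and dually the homology, vanishes in degrees below $|J|/2$. Therefore $|J|\leq 2q$.
\end{proof}

\subsection{Pushing Pairs of Points}
\begin{proposition}\label{nilpotent}
Let $\alpha,\alpha'$ be disjoint or equal arcs in an odd disc $D$, with classes $u,v$. Let $\alpha_1,\ldots,\alpha_m$ be disjoint arcs that miss $\alpha\cup\alpha'$, with classes $e_1,\ldots,e_m$, and let $G\subset I(D)$ be the subgroup fixing every $\alpha_i$. If $m>14k$, then for every choice of $u_i\in\{u,v\}$ the element
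$$\theta=\prod_{i=1}^m\big(E(u_i,e_i)^2-1\big)$$
acts locally nilpotently on the image of $H_k(G)$ in $H_k(I(D))$.
\end{proposition}
\begin{proof}
Put $S=\{1,\ldots,m\}$. For $J\subset S$, let $Q_J$ be the group of pure braids that fix every $\alpha_i$ and become trivial when the arcs $\alpha_j$, $j\in J$, are forgotten. This is the framed pure braid group of those arcs in the complement $Y_J$ of the other $\alpha_i$ and the other marked points. It is normal in $Q_S$. Let $N$ be the image of $Q_S$ in $\Gamma(D)$ and let $K=Q_S\cap I(D)$.

The group $Q_S$ normalizes $G$ and acts trivially on $G/K$. So $N$ acts on the Hochschild-Serre spectral sequence $H_p(G/K,H_q(K))\Rightarrow H_{p+q}(G)$ through its action on the coefficients. It is enough to prove that $\theta$ is locally nilpotent on $H_q(K)$ for $q\leq k$.

Let $Z_i\subset N$ be generated by $t_{e_i}^2$ and the elements $E(x,e_i)^2$, where $x$ is $u$, $v$ or some $e_j$ with $j\neq i$. The $Z_i$ generate a finitely generated abelian group $Z$. An element of $N$ sends each $e_i$ to $\pm e_i$. It also fixes $u$ and $v$ modulo the span $\mathcal E$ of the $e_i$, because $\mathcal E^\perp/\mathcal E$ is the lattice of the disc in which the $\alpha_i$ are forgotten. Hence $Z$, each $Z_i$ and each cyclic group $\langle E(e_i,e_j)^2\rangle$ is normal in $N$.

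Let $\fp$ be a prime of $\CC[Z]$ in the support of $H_q(K)$. We will show that $Z_i\subset 1+\fp$ for some $i$. Then $\theta$ lies in every prime of the support, which gives local nilpotence.

\smallskip
\emph{Claim. For each $J\subset S$ there are an $N$-conjugate $\fp'$ of $\fp$ and a set $J''\subset J$ with $|J''|\geq|J|-7k$ such that, for all $i\in J''$, the set $1+\fp'$ contains $t_{e_i}^2$, $E(u,e_i)^2$, $E(v,e_i)^2$ and every $E(e_j,e_i)^2$ with $j\in J''\cup(S-J)$.}

\smallskip
Put $R=\CC[Z]_\fp\otimes_{\CC[Z]}\CC[N]$. Then $H_q(Q_S,R)=H_q(K)_\fp\neq 0$, so $H_\bullet(Q_J,R)$ is non-zero in some degree at most $k$. Cut $Y_J$ along $\alpha$, $\alpha'$ and disjoint arcs, missing the $\alpha_i$, from the remaining marked points to $\partial D$. What is left is a disc $Y^\circ$ whose holes are $\alpha$, $\alpha'$ and the $\alpha_j$ with $j\notin J$.

Stratify the framed configuration space of $J$ in $Y_J$ according to which points lie on the cuts. If $J'$ is the set of points off the cuts, the stratum has codimension $|J-J'|$ and trivial normal bundle. Its components are aspherical, with fundamental group $Q'=P_{J'}(Y^\circ)\times\ZZ^J$. By the Gysin sequences there is a $J'$ with $|J-J'|\leq k$ for which $H_\bullet(Q',R)$ is non-zero in some degree at most $k$.

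Move the points of $J-J'$ slightly off the cuts. After a conjugation, $Q'$ is then generated by the twists about the $\alpha_i$, $i\in J$, and by pushes of the $\alpha_i$, $i\in J'$, around one another and around the holes. In particular it maps into $Z$. As a $Q'$-module, $R$ is thus a direct sum of the local rings $\CC[Z]_{\fp'}$ at conjugates of $\fp$. One summand has non-zero homology in a degree at most $k$. Since $Q'$ has a finite classifying space, Nakayama's lemma in the lowest such degree gives the same conclusion for the residue character $\chi$ of $\fp'$. The central factor $\ZZ^J$ must then lie in the kernel of $\chi$. By Lemma \ref{active}, all but at most $6k$ strands of $J'$ are inactive. Take these as $J''$. This proves the claim.

\smallskip
Apply the claim to $J=S$. By normality we obtain a set $J_1$ with $|J_1|\geq m-7k$ such that, for $i,j\in J_1$, the element $E(e_i,e_j)^2-1$ lies in every conjugate of $\fp$. Apply it again to $J=J_1$. As $m>14k$, we obtain an index $i$ and a conjugate $\fp'$ such that $1+\fp'$ contains all the generators of $Z_i$. Since $Z_i$ is normal, $Z_i\subset 1+\fp$.
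\end{proof}

We will combine this with the following elementary property of the Heisenberg group.

\begin{lemma}\label{heisenberg}
Let $R$ be the complex group ring of the group generated by $a$ and $b$, with $c=aba^{-1}b^{-1}$ central. For each $N\geq 1$, the left ideal generated by $(a-1)^N$ and $(b-1)^N$ contains a power of $c-1$.
\end{lemma}
\begin{proof}
Let $x$ be the generator of the quotient module. Over $\CC[c^{\pm1}]$ this module is spanned by the $a^ib^jx$ with $0\leq i,j<N$. It suffices to show that its fiber at each $t\neq 1$ is zero. On that finite-dimensional fiber, the semisimple part $a_s$ of $a$ satisfies $a_sx=x$ and $a_sb=tba_s$. Applying $a_s$ to $(b-1)^Nx=0$ gives $(tb-1)^Nx=0$. These two polynomials in $b$ are coprime, so $x=0$.
\end{proof}

\section{Finiteness of the Homology}
\begin{theorem}\label{finite}
For each $k$ there are $n_k$ and $w_k$ such that, for odd $n\geq n_k$, the $\Gamma$-module $M=H_k(I_n)$ has the following properties.
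\begin{enumerate}
\item $E(u,v)^4$ acts unipotently whenever $u,v$ are the classes of disjoint or equal arcs.
\item $M$ is finite-dimensional, and $\Sp_g(\ZZ)[8]$ acts on it algebraically.
\item Every constituent $W\otimes V_\lambda$ of $M$ has $|\lambda|\leq w_k$.
\end{enumerate}
The same is true of $H_k(T\Delta_g)$.
\end{theorem}
\begin{proof}
The last sentence follows because $H_k(T\Delta_g)$ is a quotient of $M$. We induct on $k$, the case $k=0$ being trivial. Whenever we use Proposition \ref{descent}, we take $s-2k\geq n_q$ for all $q<k$.

\smallskip
\emph{Unipotence.} Put $c=E(u,v)^4$. Enclose the two arcs in a disc $D_0$ with five marked points and apply Proposition \ref{descent} to $L=H(D_0)$. In every odd disc whose lattice contains $L$, the vectors $u,v$ are the classes of disjoint or equal arcs, by Lemma \ref{basic}(1). By induction, $c$ is therefore locally unipotent on $M/M^0$.

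Now let $x\in M$ come from $H_k(I(D'))$, where $D'$ has $s$ marked points and $L\subset H(D')$. Put $m=14k+1$ and assume that $n\geq s+3m$. Choose $m$ disjoint discs outside $D'$, each with three marked points. In the $i$th disc choose two arcs with one common endpoint, of classes $e_i$ and $f_i$. Set
$$a_i=E(u,e_i)^2,\qquad b_i=E(v,f_i)^2.$$
Elements with different indices commute, $c$ commutes with all of them, and a direct calculation gives $[a_i,b_i]=c$ for the right choice of sign of $f_i$.

Select one of the two arcs in each small disc. The group $I(D')$ fixes the selected arcs, so Proposition \ref{nilpotent} applies. Hence there is an $N$ such that
$$\prod_{i=1}^m(d_i-1)^Nx=0\qquad\text{for all choices of } d_i\in\{a_i,b_i\}.$$
By Lemma \ref{heisenberg} there are identities
$$(c-1)^{N'}=p_i\,(a_i-1)^N+q_i\,(b_i-1)^N,$$
with $p_i,q_i$ in the group ring of $\langle a_i,b_i\rangle$. Multiplying these $m$ identities gives $(c-1)^{mN'}x=0$. So $c$ is locally unipotent on $M^0$, and hence on $M$. Property (1) will follow from (2).

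\smallskip
\emph{Finite dimension.} By Lemma \ref{basic}(1), a primitive vector $x\in H(D)$ is a sum $u_1+\cdots+u_p$ of classes of disjoint arcs. Then
$$t_x^8=\prod_iE(u_i,u_i)^4\prod_{i<j}E(u_i,u_j)^8$$
is a product of commuting locally unipotent operators. Thus $t_x^8$ is locally unipotent on $M$ for every $x$.

Since $P_n$ has a finite classifying space, $H_\bullet(I_n)$ is the homology of a complex of finitely generated free $\CC[\Gamma]$-modules. The homology below degree $k$ is finite-dimensional, hence of type $FP_\infty$ over the arithmetic group $\Gamma$. It follows that $M$ is finitely generated over $\CC[\Gamma]$. The induced $\Sp_g(\ZZ)$-module is then finitely generated, and every $t_x$ acts locally finitely on it. By \ref{facts}(c) it is finite-dimensional. In a constituent $W\otimes V_\lambda$ of $M$, the element $t_x^8$ acts on $W$ unipotently and with finite order, so it acts trivially. Now (2) follows from \ref{facts}(b).

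\smallskip
\emph{Highest weights.} Let $w=\max_{q<k}w_q$ and $\rho=w+1$. Apply Proposition \ref{descent} again, now with $L$ the lattice of a disc with $2\rho+1$ marked points. Choose the new $s$ so large that (2) holds for $H_k(I_s)$. Let $w'\geq w$ bound $|\mu|$ for the constituents of this one module, and assume that $n\geq s+6$. The level 8 subgroup of $\Sp(L)$ acts algebraically on all the modules in the proposition, so we may regard them as representations of $\Sp_\rho$. By \ref{facts}(e), the $\Sp_\rho$-constituents $V_\mu$ of $M/M^0$ have $|\mu|\leq w$, and those of $M$ have $|\mu|\leq w'$.

Let $W\otimes V_\lambda$ be a constituent of $M$, and fix a projection of $M$ onto it. Its restriction to $\Sp_\rho$ contains $V_{(\lambda_1,\ldots,\lambda_\rho)}$, so $\lambda_1\leq w'$. If the projection kills $M^0$, then $\lambda_1+\cdots+\lambda_\rho\leq w<\rho$, which forces $|\lambda|\leq w$. Otherwise the projection is non-zero on a class that comes from a disc $D'$ with $s$ marked points. This class is fixed by $\Gamma(D'')$ for a disc $D''$ disjoint from $D'$ with $n-s-1$ marked points. So $V_\lambda$ has a non-zero vector invariant under $\Sp_{g-(s+1)/2}$, and by \ref{facts}(e) the partition $\lambda$ has at most $s+1$ rows. In both cases $|\lambda|\leq(s+1)w'$, and this bound does not depend on $n$.
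\end{proof}

\section{The Stable Cohomology}
Put $\Gamma'=[\Gamma,\Gamma]\cdot\Sp_g(\ZZ)[8]$. This is a normal subgroup of $G_g$ contained in $\Sp_g(\ZZ)[4]$. Let $\Delta'$ be its preimage in $\Delta_g$. We abbreviate $\bigwedge[y_1,y_5,\ldots]$ to $\bigwedge[y]$.

\subsection{Twisted Coefficients}
\begin{proposition}\label{twisted}
Suppose that $6(k+w)\leq 2g+1$ and $|\lambda|\leq w$. Then in degrees at most $k$ there is an isomorphism of $G_g/\Gamma'$-modules
$$H^\bullet(\Delta',V_\lambda)\cong H^\bullet(\Delta',\QQ)\otimes\cG_\lambda^\bullet.$$
\end{proposition}
\begin{proof}
The manifold $X=\Gamma'\backslash\cHH_g[0]$ is a $K(\Delta',1)$. Remove the Weierstrass points from its universal curve and divide by the involution. This gives a bundle $\cY\rightarrow X$ whose fiber $Y$ is a sphere with $2g+2$ punctures. The double cover defines a rank one local system $\cL$ on $\cY$, with $\cL\otimes\cL$ canonically trivial. We have $H^1(Y,\QQ)=U$, while $H^\bullet(Y,\cL)$ is the standard representation $V$, concentrated in degree 1.

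Let $r\leq w$ and let $\cY^r$ be the $r$th fiber power. The group $G_g/\Gamma'\times\fS_r$ acts, and the Leray spectral sequence gives
\begin{equation}\label{leray}
H^j(X,V^{\otimes r})\otimes\sgn\cong H^{j+r}(\cY^r,\cL^{\boxtimes r}).
\end{equation}
Each set partition $\pi$ of $\{1,\ldots,r\}$ defines a diagonal $\cY^\pi\subset\cY^r$. Call $\pi$ \emph{even} if all its blocks have even size, and let $\cZ$ be the union of the even diagonals.

The complement of $\cZ$ is stratified by the open parts of the diagonals for which $\pi$ has an odd block. Suppose that $\pi$ has $b$ blocks. Pull the stratum back to the family of curves $y^2=\prod_{i=1}^n(x-x_i)$. As in (\ref{circle}), this changes its cohomology only by a factor $H^\bullet(S^1)$. The pullback is the cover of $\Conf_{n+b}(\CC)$ with abelian deck group $\Gamma/\Gamma'$. Its complex cohomology with coefficients in $\cL^{\boxtimes r}$ is thus a sum of groups $H^\bullet(P_{n+b},\chi)$. Each $\chi$ takes the value $-1$ when the point of an odd block circles any $x_i$, so more than $n$ strands are active. By Lemma \ref{active} and the Gysin sequences, the complement of $\cZ$ has no cohomology in degrees at most $n/6$. Since $\cL^{\boxtimes r}$ is canonically trivial on $\cZ$, we conclude that
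\begin{equation}\label{support}
H^i(\cY^r,\cL^{\boxtimes r})\cong H^i_{\cZ}(\cY^r,\QQ)\qquad\text{for } i\leq n/6.
\end{equation}

To compute the right side, first consider the arrangement $Z\subset\CC^r$ of even diagonals. Its flats correspond to the even partitions. The Goresky-MacPherson formula \cite[Part III]{gm} gives
$$H^\bullet_Z(\CC^r,\QQ)\cong\bigoplus_{\pi\ \mathrm{even}}\beta_\pi.$$
For a single block of size $2m$, the summand is $\beta_{2m}$ in degree $3m-1$. Near a general point of a flat, $Z$ is the product of the arrangements of the blocks. So in general $\beta_\pi$ is the graded tensor product of the summands of its blocks.

The Mayer-Vietoris spectral sequence of the arrangement $\cZ$ (see \cite{petersen}) has the form
$$\bigoplus_{\pi\ \mathrm{even}}H^\bullet(\cY^\pi,\QQ)\otimes\beta_\pi\implies H^\bullet_{\cZ}(\cY^r,\QQ).$$
It is equivariant, and its differentials are $H^\bullet(\cY^r,\QQ)$-linear. Each diagonal is a retract of $\cY^r$, so the left side is generated as a module by the spaces $1\otimes\beta_\pi$. Placing three branch points at $0,1,\infty$ defines a submersion $\cY^r\rightarrow\CC^r$ under which $Z$ pulls back to $\cZ$. The generators therefore come from the spectral sequence of $Z$, which degenerates by the Goresky-MacPherson formula. Hence so does that of $\cZ$.

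The logarithmic forms $dx/(x-x_i)$ satisfy the hypothesis of the Leray-Hirsch theorem, so $H^\bullet(\cY^\pi,\QQ)\cong H^\bullet(X,\QQ)\otimes H^\bullet(Y,\QQ)^{\otimes\pi}$. The groups that act are finite, so all the filtrations involved split equivariantly.

Now let $A$ be a vector space of dimension at least $w$. Combine the above with (\ref{leray}) and (\ref{support}), tensor with $\sgn\otimes A^{\otimes r}$, and take $\fS_r$-coinvariants. The shift by $r$ puts a block of size $2m$ in degree $m-1$, and $\sgn$ is trivial on the exchange of two even blocks. We obtain $H^\bullet(X,\QQ)$ tensored with the free graded-commutative algebra on the spaces $H^\bullet(Y,\QQ)\otimes\BB_m(A)$, for $m\geq 1$, with $\BB_m(A)$ in degree $m-1$. That is,
$$H^\bullet(X,\Sym(V\otimes A))\cong H^\bullet(X,\QQ)\otimes\Sym({\textstyle\bigwedge^2}A)\otimes\cG(A)$$
in cohomological degrees at most $k$ and in degrees at most $w$ in $A$. On the other hand, classical invariant theory gives
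$$\Sym(V\otimes A)\cong\Sym({\textstyle\bigwedge^2}A)\otimes\bigoplus_\lambda V_\lambda\otimes\Sch_\lambda(A)$$
in degrees at most $g$ in $A$. Cancel the factor $\Sym(\bigwedge^2A)$ by induction on the degree in $A$, and compare the multiplicities of $\Sch_\lambda(A)$.
\end{proof}

\subsection{Passing to the Torelli Group}
\begin{proposition}\label{transfer}
Fix $k$ and let $g$ be sufficiently large. For every finite-dimensional complex representation $R$ of $G_g$ there is, in degrees at most $k$, an isomorphism
$$H^\bullet(\Delta_g,R)\otimes{\textstyle\bigwedge}[y]\cong\big(H^\bullet(T\Delta_g,\CC)\otimes R\big)^{G_g}$$
that extends the restriction map.
\end{proposition}
\begin{proof}
The group $\Delta_g$ has the rational cohomology of $M_{0,2g+2}/\fS_{2g+2}$, which is that of a point. So we can choose integral multiples of the generators in \ref{facts}(d) that vanish on $\Delta_g$. Those of degree at most $k+2$ define a map $BG_g\rightarrow K=\prod K(\ZZ,4i-2)$. Let $F$ be its homotopy fiber, and let $F'$ be that of the composition $B\Delta_g\rightarrow K$. The composition is null-homotopic, so $F'\simeq B\Delta_g\times\Omega K$ over $B\Delta_g$. Thus $H^\bullet(F',R)$ is the left side of the isomorphism, in degrees at most $k$.

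By \ref{facts}(a) and (d), every finite-dimensional representation $R'$ of $G_g$ satisfies $H^\bullet(G_g,R')=H^\bullet(G_g,\QQ)\otimes(R')^{G_g}$ in degrees less than $g$. The Serre spectral sequence of $\Omega K\rightarrow F\rightarrow BG_g$ is then a Koszul complex in low degrees. Hence $H^p(F,R')=0$ for $0<p\leq k+1$.

The map $F'\rightarrow F$ has fiber $BT\Delta_g$. By Theorem \ref{finite} we may take $R'=H^q(T\Delta_g,\CC)\otimes R$ for $q\leq k$. So the spectral sequence of this map identifies $H^q(F',R)$ with $(H^q(T\Delta_g,\CC)\otimes R)^{G_g}$ for $q\leq k$.
\end{proof}

\subsection{The Level}
Let $W$ be an irreducible representation of $\Gamma/\Sp_g(\ZZ)[8]$. The subgroup $\Sp_g(\ZZ)[4]/\Sp_g(\ZZ)[8]$ is central and is generated by the $t_x^4$. Write $(-1)^{q(x)}$ for the scalar by which $t_x^4$ acts on $W$. Then $q$ is an $\FF_2$-valued quadratic form on $H(D)/2H(D)$; let $b$ be its bilinear form. Expanding modulo 8 shows that
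\begin{equation}\label{commutator}
[t_x^2,t_y^2]\ \text{ acts on $W$ as }\ (-1)^{\langle x,y\rangle\,b(x,y)}.
\end{equation}
The $t_x^2$ generate $\Gamma$, so $W$ is one-dimensional exactly when $b=0$. We write $ij$ for a pair of marked points, regarded as an element of $H(D)/2H(D)$.

\begin{lemma}\label{level}
Fix $k$ and let $g$ be sufficiently large. In degrees at most $k$:
\begin{enumerate}
\item $\Gamma'$ acts algebraically on $H^\bullet(T\Delta_g,\CC)$;
\item $H^\bullet(\Delta',\QQ)=H^\bullet(\Delta_g[4],\QQ)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $W\otimes V_\lambda$ be a $\Gamma$-constituent. By Theorem \ref{finite}, $W$ is trivial on $\Sp_g(\ZZ)[8]$ and $b$ vanishes on any two disjoint pairs. For distinct $h,i,j,l$ it follows that $b(hi,hj)=b(hi,hl)$. Also $b(hi,hj)=b(hi,ij)$, since $b$ is alternating. So $b$ takes the same value $\varepsilon$ on any two pairs with exactly one common point.

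Suppose that $\varepsilon=1$. Then $q(hi)+q(hj)+q(ij)=1$, so every triple of marked points contains a pair with $q=1$. We obtain $\lfloor n/3\rfloor$ disjoint pairs whose full twists have only the eigenvalues $\pm\sqrt{-1}$ on $W\otimes V_\lambda$. By Lemma \ref{matching} and (\ref{circle}), $H^\bullet(\Delta_g[2],W^*\otimes V_\lambda)$ vanishes in degrees at most $k$. This contradicts Proposition \ref{transfer} for the representation of $G_g$ induced from $W^*\otimes V_\lambda$. Hence $b=0$, and $W$ is trivial on $\Gamma'$.

(2) The space $H^\bullet(\Delta',\CC)$ is the sum of the $H^\bullet(\Delta_g[2],\chi)$ over the characters $\chi$ of $\Gamma/\Gamma'$. Suppose that $\chi$ contributes in a degree at most $k$ and that $n>6k$. By (\ref{circle}) and Lemma \ref{active}, some strand $h$ is inactive, so $q(hi)=0$ for all $i$. Since $q$ is linear, $q=0$. Thus $\chi$ is trivial on $\Sp_g(\ZZ)[4]$.
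\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $w$ be the largest of $4k$ and the numbers $w_0,\ldots,w_k$ of Theorem \ref{finite}. Take $g$ sufficiently large and $j\leq k$. By that theorem and Lemma \ref{level}(1), $H^j(T\Delta_g,\CC)$ is a finite sum of $G_g$-modules $W\otimes V_\lambda$, where $|\lambda|\leq w$ and $W$ is an irreducible representation of $G_g/\Gamma'$.

Apply Proposition \ref{transfer} to $R=W^*\otimes V_\lambda$. It shows that the multiplicity of $W\otimes V_\lambda$ equals the multiplicity of $W$ in the degree $j$ part of $H^\bullet(\Delta',V_\lambda)\otimes\bigwedge[y]\otimes\CC$. Finite-dimensional rational representations that are isomorphic over $\CC$ are isomorphic over $\QQ$. So in degrees at most $k$,
$$H^\bullet(T\Delta_g,\QQ)\cong{\textstyle\bigwedge}[y]\otimes\bigoplus_{|\lambda|\leq w}H^\bullet(\Delta',V_\lambda)\otimes V_\lambda.$$
By Proposition \ref{twisted} and Lemma \ref{level}(2), we may replace $H^\bullet(\Delta',V_\lambda)$ by $H^\bullet(\Delta_g[4],\QQ)\otimes\cG^\bullet_\lambda$. Finally, $\cG_\lambda^j=0$ when $j\leq k$ and $|\lambda|>w$.
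\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (2) is immediate from Theorem \ref{main}. Part (3) is Proposition \ref{transfer} for the regular representation of $G_g/\Sp_g(\ZZ)[4]$.

For (1), the dimensions of $V_\lambda$ and of $\cG_\lambda^j$ are polynomials in $g$ for large $g$, so it remains to treat $\Delta_g[4]$. The group $\Gamma/\Sp_g(\ZZ)[4]$ is elementary abelian of rank $\binom n2$, and so equals $H_1(P_n,\ZZ/2\ZZ)$. Its characters $\chi_\Theta$ are indexed by the graphs $\Theta$ on the $n$ strands. Let $p_a(t)$ be the sum of the Poincar\'e polynomials of $H^\bullet(P_a,\chi_\Theta)$ over the graphs on $\{1,\ldots,a\}$ with no isolated vertex, with $p_0=1$. Forget the isolated vertices one at a time. The Leray-Hirsch theorem and (\ref{circle}) give
\begin{equation}\label{graphs}
(1+t)\sum_j\dim H^j(\Delta_g[4],\QQ)\,t^j=\sum_a\binom na\,p_a(t)\prod_{i=a}^{n-1}(1+it).
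\end{equation}
By Lemma \ref{active}, only the terms with $a\leq 6j$ contribute to the coefficient of $t^j$. That coefficient is therefore a polynomial in $n=2g+1$ for large $n$.
\end{proof}

\end{document}
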